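\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\bk}{\mathbf k}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{thm}{\sc Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{lemma}[theo]{\sc Lemma}
\newtheorem{conj}[theo]{\sc Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{\sc Definition}
\newtheorem{construction}[theo]{\sc Construction}
\newtheorem{nota}[theo]{\sc Notation}
\newtheorem*{convention}{\sc Convention}
\numberwithin{equation}{section}

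\begin{document}

\title[Prevalence of stable ergodicity for center bunched systems]
{$C^r$-prevalence of stable ergodicity for center bunched systems: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Leguil and Zhang on the
$C^r$-prevalence of stable accessibility and stable ergodicity, for
$2\le r\le\infty$. The proof needs neither pinching nor dynamical coherence,
and it applies to all center bunched partially hyperbolic diffeomorphisms:
in an open and dense set of finite-dimensional families of such maps, every
member is $C^1$-stably accessible. Together with the ergodicity theorem of
Burns and Wilkinson, this proves the Pugh--Shub stable ergodicity conjecture
in the center bunched class. The main step is to find, before perturbing,
a family of $su$-paths with an almost constant endpoint. Lebesgue's covering
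theorem provides one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How common is ergodicity among smooth conservative systems? By KAM theory it
can fail on an open set of systems, and by the work of Hopf, Anosov and Sinai
it holds on the open set of uniformly hyperbolic ones. Grayson, Pugh and Shub
\cite{GPS} discovered that a weaker kind of hyperbolicity can also make
ergodicity persist. We work on a closed connected manifold $X$ of dimension
$d$, with a smooth volume form $\Vol$.

\begin{defi}[Partial hyperbolicity, center bunching]\label{def:ph}
A map $f\in\Diff^1(X)$ is \emph{partially hyperbolic} if there are a
continuous invariant splitting $TX=E^s_f\oplus E^c_f\oplus E^u_f$ into nonzero
bundles, a Riemannian metric, and continuous functions on $X$ with
$\bar\chi^s,\bar\chi^u>0$ and $-\bar\chi^s<\bar\chi^c\le\hat\chi^c<\bar\chi^u$,
such that unit vectors $v^*\in E^*_f$ satisfy
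\[
\|Df(v^s)\|<e^{-\bar\chi^s},\qquad
e^{\bar\chi^c}<\|Df(v^c)\|<e^{\hat\chi^c},\qquad
e^{\bar\chi^u}<\|Df(v^u)\|.
\]
It is \emph{center bunched} if these data can be chosen so that
\begin{equation}\label{eq:bunch}
\hat\chi^c-\bar\chi^c<\min(\bar\chi^s,\bar\chi^u).
\end{equation}
\end{defi}

Both conditions are $C^1$-open and pass from $f$ to $f^{-1}$. A map in
$\Diff^2(X,\Vol)$ is \emph{$C^1$-stably ergodic} if all $C^1$-nearby maps in
$\Diff^2(X,\Vol)$ are ergodic.

\begin{conj}[Pugh--Shub \cite{PS}]\label{conj}
For $r\ge2$, the stably ergodic maps are $C^r$-dense in the set of partially
hyperbolic maps in $\Diff^r(X,\Vol)$.
\end{conj}

\subsection{Stable ergodicity and accessibility}

The bundles $E^s_f$ and $E^u_f$ are tangent to invariant foliations $\cW^s_f$
and $\cW^u_f$.

\begin{defi}[Accessibility]
An \emph{$su$-path} is a finite chain of \emph{legs}, each contained in a leaf
of $\cW^s_f$ or $\cW^u_f$. The points that can be joined to $x$ by such paths
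form the \emph{accessibility class} of $x$. The map $f$ is \emph{accessible}
if it has a single class, and \emph{$C^1$-stably accessible} if all
$C^1$-nearby maps are accessible.
\end{defi}

The program of Pugh and Shub \cite{PS2} is to show that accessibility implies
ergodicity, and that stable accessibility is dense. Under center bunching,
the first half is known.

\begin{theo}[Burns--Wilkinson {\cite[Theorem 0.1]{BW}}]\label{thm:BW}
Every accessible, center bunched, partially hyperbolic map in
$\Diff^2(X,\Vol)$ is ergodic.
\end{theo}

The second half was proved in the $C^1$ topology by Dolgopyat and Wilkinson
\cite{DW}, and the $C^1$ version of Conjecture \ref{conj} by Avila, Crovisier
and Wilkinson \cite{ACW}. For $r\ge2$, density of stable accessibility is known
when the center dimension $c$ is one \cite{RHRHU,BHHTU}, for several classes
with $c=2$ \cite{HS,AV,LP}, and for certain skew products \cite{BW2,Z}.

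The closest earlier result is the main theorem of Leguil and Zhang
\cite[Theorem E]{LZ}. It concerns a dynamically coherent, center bunched map
$f$. If $c=1$, the map is assumed to be plaque expansive. If $c>1$, it is
assumed to satisfy a pinching inequality that becomes stronger as $c$ grows,
and to have either a uniformly compact center foliation or $C^1$ bundles
$E^c_f\oplus E^s_f$ and $E^c_f\oplus E^u_f$. The conclusion is that
$C^1$-stable accessibility is prevalent in the $C^r$-$J$-Kolmogorov sense
(Definition \ref{def:prev}) in a $C^1$-neighbourhood of $f$, for all
$J\ge J_0(d)$, with or without preservation of volume. Density of stable
ergodicity follows in the conservative case. We prove these conclusions from
center bunching alone.

\begin{thm}\label{thmA}
Let $2\le r\le\infty$, and let $\cB$ be the $C^1$-open set of center bunched
partially hyperbolic maps in $\Diff^r(X)$, or in $\Diff^r(X,\Vol)$. For every
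$J\ge1$, $C^1$-stable accessibility is prevalent in $\cB$ in the
$C^r$-$J$-Kolmogorov sense, and it is $C^r$-dense in $\cB$. In the volume
preserving case, the same holds for $C^1$-stable ergodicity.
\end{thm}

Thus \cite[Theorem E]{LZ} holds with $\cB$ as the neighbourhood and $J_0=1$.
We say nothing about Conjecture \ref{conj} outside the center bunched class.

\subsection{Examples}

If $Df^{\pm n}|_{E^c_f}$ grows subexponentially, then \eqref{eq:bunch} holds
in an adapted metric. This is the case for partially hyperbolic toral
automorphisms and translations of compact quotients of $\mathrm{SL}(n,\R)$,
with the neutral bundle as center, and for isometric extensions of Anosov
maps. Theorem \ref{thmA} therefore applies near all of these, without the
pinching required in \cite{LZ}.

\subsection{Idea of the proof}

A $C^r$-small perturbation moves the endpoint of a short $su$-path by a tiny
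amount, which may be far smaller than the variation of that endpoint when the
path is deformed. Leguil and Zhang deal with this by bounding the H\"older
exponent of the endpoint map and applying a criterion of Bonk and Kleiner
\cite{BK}. This is the reason for their pinching condition.

We instead deform the path in such a way that its endpoint hardly moves. Take
$su$-paths with $d+1$ unstable legs of variable lengths. Their endpoint is a
continuous map $[0,1]^{d+1}\to\R^d$. By Lebesgue's covering theorem, it is
constant, to any given precision, along a curve that joins two opposite faces
of the cube. Along this curve one of the legs grows from zero to full length.
Now apply a shear of size $\epsilon$ around that leg, in a center direction
$e_j$. However small $\epsilon$ is, the endpoint then runs along a segment
$[0,\epsilon]e_j$, up to an error much smaller than $\epsilon$. Doing this in
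each center direction and adding two legs, we get a family of paths whose
endpoints fill a cube. With $N$ independent copies of the construction we get
an $N$-dimensional space of successful perturbations. When $N>J+d$, the
pigeonhole principle gives one perturbation that succeeds at all nearby points
and parameters.

The only estimate needed is Proposition \ref{prop:follow}, which we prove
directly. Apart from it, the proof of accessibility uses the stable manifold
theorem and the two classical results in Subsection \ref{sub:top}. It needs no
center foliation, leaf conjugacy, H\"older estimate, spanning family of center
disks, or genericity of periodic orbits, and no lemma from \cite{LZ}.

Several ideas are borrowed. Perturbing by localized divergence-free fields
with long return times, and using many independent paths to beat the number of
points and parameters, come from \cite{Z,LZ}; the latter idea is associated in
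\cite{LZ} with Avila. The passage from $c$ approximate segments to an open
class is the degree argument of \cite{DW}. Perturbations of closed $su$-loops
are used for $c=2$ in \cite{LP}. Proposition \ref{prop:follow} is a pointwise
analogue of the $C^1$ regularity of center bunched holonomies \cite{PSW}, and
its proof follows the fake foliation method of \cite{BW}. Lemma
\ref{lem:fiber} is a standard fact of dimension theory. What we have not found
elsewhere is its use to choose the paths to be perturbed.

\begin{convention}
The distances $d_{C^1}$ and $d_{C^2}$ are defined through a fixed smooth
embedding of $X$ in a Euclidean space. On $\R^n$, $|\cdot|$ is the maximum
norm.
\end{convention}

\section{Main result}

We prove a statement with no exceptional parameters.

\begin{thm}\label{thmB}
Let $r$ and $\cB$ be as in Theorem \ref{thmA}, and let $J\ge1$. In the space of
$C^r$-$J$-families in $\cB$, the families all of whose members are
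$C^1$-stably accessible form an open and dense set.
\end{thm}

Theorem \ref{thmA} follows at once. Prevalence is immediate from the
definition, and density is obtained by approximating a constant family. Since
center bunching is $C^1$-open, Theorem \ref{thm:BW} shows that a volume
preserving $C^1$-stably accessible map in $\cB$ is $C^1$-stably ergodic.

\section{Preliminaries}

\subsection{Prevalence}

We use the definitions of \cite{LZ}.

\begin{defi}[Families, prevalence]\label{def:prev}
Let $\cU$ be open in $\Diff^r(X)$ or $\Diff^r(X,\Vol)$. A
\emph{$C^r$-$J$-family} in $\cU$ is a family $\{f_\omega\}_{\omega\in[0,1]^J}$
of maps in $\cU$ for which the derivatives
$\partial_\omega^i\partial_x^jf_\omega(x)$, $0\le i,j\le r$, exist and are
continuous in $(\omega,x)$. Families are topologized by uniform convergence of
each of these derivatives. A property is \emph{prevalent in $\cU$ in the
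$C^r$-$J$-Kolmogorov sense} if, for a residual set of families, it holds for
almost every $\omega$.
\end{defi}

For $r\ge2$, the map $\omega\mapsto f_\omega$ is continuous for $d_{C^2}$ and
Lipschitz for $d_{C^1}$. By the chain rule, if a smooth diffeomorphism $\Phi$
tends to $\Id$ in the $C^\infty$ topology, then the family
$\{\Phi\circ f_\omega\}$ tends to $\{f_\omega\}$.

\subsection{Partially hyperbolic diffeomorphisms}

We use the stable manifold theorem in the following form \cite{HPS}. For
$*=s,u$, the bundle $E^*_g$ is tangent to a unique $g$-invariant foliation
$\cW^*_g$ with $C^1$ leaves. The spaces $E^s_g(x)$, $E^c_g(x)$, $E^u_g(x)$, and
the disks of any fixed radius around $x$ in $\cW^*_g(x)$, depend continuously
on $(g,x)$, where $g$ varies in the $C^1$ topology.

Two distinct periodic points cannot be backward asymptotic. Hence
\emph{every unstable leaf contains a non-periodic point}.

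\subsection{Two topological theorems}\label{sub:top}

\begin{theo}[Lebesgue; see {\cite[Chapter IV]{HW}}]\label{thm:leb}
If each point of $[0,1]^n$ belongs to at most $n$ members of a finite open
cover, then some member meets two opposite faces of the cube.
\end{theo}

\begin{theo}[Poincar\'e--Miranda; see \cite{Ku}]\label{thm:PM}
Let $\Psi\colon[0,1]^n\to\R^n$ be continuous. Suppose that for each $i$, the
coordinate $\Psi_i$ is positive on one of the faces $\{t_i=0\}$, $\{t_i=1\}$
and negative on the other. Then $\Psi$ has a zero.
\end{theo}

\section*{Standing hypotheses for Sections \ref{sec:pert}--\ref{sec:paths}}

We fix a center bunched partially hyperbolic map $f\in\Diff^2(X)$, a
non-periodic point $p$ of $f$, and an integer $N\ge1$. We set $c:=\dim E^c_f$
and $M:=Nc(d+1)$.

We also fix smooth coordinates near $p$ in which $p=0$, the density of $\Vol$
is constant, and each space $\E^*:=E^*_f(p)$ is spanned by coordinate vectors.
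To get constant density, replace the first coordinate of any chart by a
primitive of the density in that variable; then make a linear change of
coordinates. Let $\pi^*$ be the coordinate projection onto $\E^*$. Let
$e_1,\dots,e_c$ be the coordinate vectors in $\E^c$, and choose coordinate
vectors $e_s\in\E^s$ and $e_u\in\E^u$. The coordinate along $e_u$ is called
$\xi$.

There is a small scale $\sigma>0$, and \emph{the symbols $O$ and $o$ refer to
the limit $\sigma\to0$}. They are uniform in all maps, points and times under
consideration. When they occur in a hypothesis, they stand for a given
constant or a given function tending to zero. The bounds in the conclusion,
and the required smallness of $\sigma$, depend only on these and on the fixed
data.

For $*=s,u$ and $(g,z,a)$ in a neighbourhood of $(f,0,0)$ in
$\Diff^1(X)\times\R^d\times\E^*$, the local leaf of $\cW^*_g$ through $z$ is a
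graph over $\E^*$. It has a unique point $z'=S^*_g(z,a)$ with
$\pi^*(z'-z)=a$. We call $(z,z')$ a \emph{local leg} of $g$, of type $*$ and
with \emph{increment} $a$. The map $S^*$ is continuous in $(g,z,a)$, and
continuity of the bundles gives
\begin{equation}\label{eq:leg}
S^*_g(z,a)=z+a+o(|a|)\qquad\text{if }d_{C^1}(g,f),\ |z|,\ |a|\text{ are }o(1).
\end{equation}

\section{Localized perturbations}\label{sec:pert}

\subsection{Constructing the vector fields}

\begin{construction}\label{con}
Divide $\{1,\dots,M\}$ into $Nc$ \emph{blocks} $\cI_1,\dots,\cI_{Nc}$ of $d+1$
consecutive integers, and divide the blocks into $N$ \emph{groups} of $c$
consecutive blocks. Set $j(k):=j$ when $k$ lies in the $j$-th block of its
group.

For $1\le k\le M$, let $\Lambda_k\subset\R^d$ be the segment $ke_s+[0,M]e_u$.
Fix a smooth function $H_k$ supported in the $\frac13$-neighbourhood of
$\Lambda_k$ and equal to $\xi^2/2$ on its $\frac14$-neighbourhood. The vector
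fields
\[
W_k:=(\partial_{e_u}H_k)\,e_{j(k)}-(\partial_{e_{j(k)}}H_k)\,e_u
\]
are divergence-free and have disjoint supports, and $W_k=\xi\,e_{j(k)}$ on the
$\frac14$-neighbourhood of $\Lambda_k$. For $b\in\R^M$ put
\[
V_b(z):=\sum_{k=1}^Mb_kW_k(z/\sigma),
\]
extend $V_b$ by zero to $X$, and let $\Phi_b$ be its time-one map.
\end{construction}

The maps $\Phi_b$ preserve $\Vol$, are supported within distance $O(\sigma)$ of
$p$, and satisfy $\Phi_{b+b'}=\Phi_b\circ\Phi_{b'}$. For fixed $\sigma$, they
tend to $\Id$ in the $C^\infty$ topology as $b\to0$. We have $V_b=O(|b|)$ and
$DV_b=O(|b|/\sigma)$. Hence, for $|b|\le\sigma^2$,
\begin{equation}\label{eq:Phi}
D\Phi_b=\Id+O(|b|/\sigma),\qquad
\Phi_b(y)=y+V_b(x)+o(|b|)\quad\text{if }y=x+O(|b|).
\end{equation}

\subsection{Following a leg after perturbation}

In the rest of this section, $F,F'\in\Diff^2(X)$ and $\Delta\in\R^M$ satisfy
\begin{equation}\label{eq:H}
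0<\epsilon:=|\Delta|\le\sigma^2,\qquad
d_{C^2}(F,f)=o(1),\qquad d_{C^1}(F,F')=O(\epsilon),
\end{equation}
and we set $G:=\Phi_\Delta\circ F'$. By \eqref{eq:Phi}, $d_{C^1}(G,f)=o(1)$.

\begin{prop}\label{prop:follow}
Let $(x,x')$ be a local leg of $F$ of type $*$, with $x,x'=O(\sigma)$, and let
$y=x+O(\epsilon)$. Then two local legs of $G$ lead from $y$ to a point
$y'=x'+O(\epsilon)$ such that
\[
\pi^c(y'-x')=\pi^c(y-x)+o(\epsilon)+
\begin{cases}
0&\text{if }*=s,\\
\pi^c\big(V_\Delta(x')-V_\Delta(x)\big)&\text{if }*=u.
\end{cases}
\]
The types of these legs depend only on $*$. For fixed $F$, $F'$ and $\Delta$,
their ends depend continuously on $(x,x',y)$.
\end{prop}

We start with the case $*=s$. The first leg will take $y$ to a point whose
orbit leaves that of $x$ slowly. The second will be almost a translate of
$(x,x')$.

\begin{nota}
Put $\nu:=e^{-\bar\chi^s}$ and $\gamma:=e^{\bar\chi^c}$. By Definition
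\ref{def:ph} and \eqref{eq:bunch}, there is a continuous function $\mu$ with
\[
\max(1,e^{\hat\chi^c})<\mu<\min(e^{\bar\chi^u},\gamma/\nu).
\]
In particular $\nu<\gamma<\mu$ and $\theta:=\max_X(\nu\mu/\gamma)<1$. Set
$x_n:=F^n(x)$, $A_n:=DF(x_n)$ and $\mu_n:=\mu(x_0)\cdots\mu(x_{n-1})\ge1$, and
define $\nu_n$ and $\gamma_n$ likewise.

Superscripts on a tangent vector $v$ denote components in the splitting of
$F$, with $v^{cs}=v^c+v^s$ and $v^{cu}=v^c+v^u$. From now on $\|v\|$ is the
largest of the Riemannian lengths of $v^s,v^c,v^u$. For some $\kappa>0$
independent of $\sigma$, and with $\gamma,\mu$ evaluated at $x_n$, we have
\begin{equation}\label{eq:rates}
\begin{aligned}
\|A_nv^s\|&\le(\gamma-\kappa)\|v^s\|,&\qquad
\|A_nv^{cu}\|&\ge(\gamma+\kappa)\|v^{cu}\|,\\
\|A_nv^{cs}\|&\le(\mu-\kappa)\|v^{cs}\|,&
\|A_nv^u\|&\ge(\mu+\kappa)\|v^u\|.
\end{aligned}
\end{equation}

Let $\exp$ be the exponential map of a fixed auxiliary smooth metric that is
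Euclidean in our coordinates near $p$. Thus $\exp_x(v)=x+v$ for small $v$. Put
$\delta:=\sqrt\sigma$. On the ball $B_n\subset T_{x_n}X$ of radius $2\delta$,
define
\[
F_n:=\exp_{x_{n+1}}^{-1}\circ F\circ\exp_{x_n},\qquad
G_n:=\exp_{x_{n+1}}^{-1}\circ G\circ\exp_{x_n}.
\]
\end{nota}

We have $F_n(0)=0$, $DF_n(0)=A_n$ and $D^2F_n=O(1)$. By \eqref{eq:Phi} and
\eqref{eq:H},
\begin{equation}\label{eq:Gn}
G_n(0)=O(\epsilon),\qquad \Lip(G_n-F_n)=O(\epsilon/\sigma),\qquad
\Lip(G_n-A_n)=o(1).
\end{equation}
For each fixed $n\ge0$, the set $F'(\exp_{x_n}B_n)$ shrinks to
$f^{n+1}(p)\ne p$ as $\sigma\to0$. It therefore eventually misses the support
of $\Phi_\Delta$, and then $G=F'$ on $\exp_{x_n}B_n$. So there is an integer
$R=R(\sigma)$, tending to infinity as $\sigma\to0$, such that
\begin{equation}\label{eq:return}
\Lip(G_n-F_n)=O(\epsilon)\qquad\text{for }0\le n<R.
\end{equation}

\begin{lemma}\label{lem:slow}
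The local unstable leaf of $G$ through $y$ contains a point $\bar y$, depending
continuously on $(x,y)$, with the following property. For some integer $m\ge0$
with $\mu_m^{-1}=O(\epsilon/\delta)$, and for all $0\le n\le m$,
\[
G^n(\bar y)=\exp_{x_n}(\zeta_n),\qquad \|\zeta_n\|\le\delta,\qquad
\|\zeta_n\|=O(\epsilon\mu_n).
\]
\end{lemma}

\begin{proof}
We use Perron's method. Translated by $-x$, the leaf contains the graph of a
map $h$ from the $\sigma$-ball of $E^u_F(x)$ to $E^c_F(x)\oplus E^s_F(x)$, with
$\Lip(h)=o(1)$ and $h(0)=O(\epsilon)$. Let $\rho_n$ be the radial retraction of
$T_{x_n}X$ onto its $\delta$-ball, which is $2$-Lipschitz, and let
$\Theta_n:=(G_n-A_n)\circ\rho_n$. By \eqref{eq:Gn}, $\Lip(\Theta_n)=o(1)$ and
$\Theta_n(0)=O(\epsilon)$.

Consider sequences $\zeta=(\zeta_n)_{n\ge0}$ with $\zeta_n\in T_{x_n}X$, normed
by $\|\zeta\|_\mu:=\sup_n\|\zeta_n\|/\mu_n$. On the ball
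$\|\zeta\|_\mu\le\sigma$, define $\cT$ by
\begin{gather*}
(\cT\zeta)_0^{cs}=h(\zeta_0^u),\qquad
(\cT\zeta)_{n+1}^{cs}=A_n\zeta_n^{cs}+\Theta_n(\zeta_n)^{cs},\\
(\cT\zeta)_n^u=A_n^{-1}\big(\zeta_{n+1}^u-\Theta_n(\zeta_n)^u\big).
\end{gather*}
By \eqref{eq:rates}, its Lipschitz constant is at most
\[
\max_X\,\max\Big(o(1),\ \frac{\mu-\kappa+o(1)}{\mu},\
\frac{\mu+o(1)}{\mu+\kappa}\Big),
\]
which is smaller than $1$ and bounded away from it. Moreover
$\|\cT0\|_\mu=O(\epsilon)=o(\sigma)$. So $\cT$ maps the ball into itself, and
has a fixed point with $\|\zeta\|_\mu\le K\epsilon$ for a constant $K\ge1$. The
vector $\zeta_0$ is the uniform limit of the vectors $(\cT^i0)_0$, each of
which is continuous in $(x,y)$. Hence $\bar y:=x+\zeta_0$ is continuous in
$(x,y)$, and it lies on the leaf.

The fixed point satisfies $\zeta_{n+1}=A_n\zeta_n+\Theta_n(\zeta_n)$, which
equals $G_n(\zeta_n)$ whenever $\|\zeta_n\|\le\delta$. As $\min\mu>1$, there is
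a largest $m$ with $K\epsilon\mu_m\le\delta$. It has the stated properties.
\end{proof}

\begin{lemma}\label{lem:translate}
If $*=s$, the point $y':=S^s_G(\bar y,\pi^s(x'-x))$ satisfies
\[
y'-x'=\bar y-x+o(\epsilon).
\]
\end{lemma}

\begin{proof}
Join $\bar y$ to $y'$ by a stable arc of $G$ of length $O(\sigma)$. Within
distance $O(\delta)$ of $x_n$, the map $DG$ contracts $E^s_G$ by a factor
smaller than $\nu(x_n)<1$. By induction and Lemma \ref{lem:slow}, the $n$-th
image of the arc stays in that region and has length $O(\sigma\nu_n)$, for
$n\le m$. The same holds for $F$ and an arc from $x$ to $x'$. So for $n\le m$
we may write
\[
F^n(x')=\exp_{x_n}(v_n),\quad G^n(y')=\exp_{x_n}(\zeta_n+v_n+w_n),\quad
\|v_n\|,\|w_n\|=O(\sigma\nu_n).
\]
We must show that $w_0=(y'-x')-(\bar y-x)$ is $o(\epsilon)$.

For $n<m$ we have $w_{n+1}=G_n(\zeta_n+v_n+w_n)-G_n(\zeta_n)-F_n(v_n)$, that is,
\begin{align*}
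w_{n+1}={}&\big[G_n(\zeta_n+v_n+w_n)-G_n(\zeta_n+v_n)\big]\\
&+\big[(G_n-F_n)(\zeta_n+v_n)-(G_n-F_n)(\zeta_n)\big]\\
&+\big[F_n(\zeta_n+v_n)-F_n(\zeta_n)-F_n(v_n)\big].
\end{align*}
All the arguments lie in $B_n$, since $\sigma=o(\delta)$. By \eqref{eq:Gn} and
\eqref{eq:return}, the first bracket is $A_nw_n+o(\|w_n\|)$, and the second is
$O(\epsilon\sigma\nu_n)$ for $n<R$ and $O(\epsilon\nu_n)$ for $n\ge R$. The
third is $O(\|\zeta_n\|\|v_n\|)=O(\epsilon\sigma\nu_n\mu_n)$. Therefore
\[
w_{n+1}=A_nw_n+o(\|w_n\|)+\eta_n,\qquad
\|\eta_n\|=O\big(\epsilon\nu_n\mu_n(\sigma+\mathbf 1_{n\ge R})\big).
\]

The function $Q(w):=\|w^{cu}\|-\|w^s\|$ is $2$-Lipschitz, and
\eqref{eq:rates} gives $Q(A_nw)\ge\gamma(x_n)Q(w)+\kappa\|w\|$. The last term
absorbs the error $o(\|w_n\|)$, so
\[
Q(w_{n+1})\ge\gamma(x_n)Q(w_n)-2\|\eta_n\|.
\]
Divide by $\gamma_{n+1}$ and sum over $n<m$. Since
$\nu_n\mu_n/\gamma_n\le\theta^n$, we obtain
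\begin{align*}
Q(w_0)\le\frac{\|w_m\|}{\gamma_m}+2\sum_{n<m}\frac{\|\eta_n\|}{\gamma_{n+1}}
&\le O\Big(\frac{\sigma}{\mu_m}\Big)
+O(\epsilon)\sum_{n\ge0}\theta^n(\sigma+\mathbf 1_{n\ge R})\\
&=O\big(\epsilon(\sqrt\sigma+\theta^R)\big)=o(\epsilon).
\end{align*}
Finally, $\pi^sw_0=0$ by the choice of $y'$, and the splitting of $F$ at $x$
tends to that of $f$ at $p$. So $\|w_0^s\|=o(\|w_0\|)$, and hence
$\|w_0\|\le2Q(w_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:follow}]
For $*=s$, take the legs $(y,\bar y)$ and $(\bar y,y')$. The first has length
$O(\epsilon)$, so $\pi^c(\bar y-y)=o(\epsilon)$ by \eqref{eq:leg}. Lemma
\ref{lem:translate} gives the result. Note that we have used nothing about
$\Phi_\Delta$ except \eqref{eq:Phi} and the size of its support.

For $*=u$, we reverse time. The map $f^{-1}$ is center bunched, and $p$ is not
periodic for it. Since $F$ is bounded in $C^2$, conditions \eqref{eq:H} hold
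for $(f^{-1},F^{-1},F'^{-1},-\Delta)$. The corresponding perturbed map is
\[
\widetilde G:=\Phi_{-\Delta}\circ F'^{-1}
=\Phi_\Delta^{-1}\circ G^{-1}\circ\Phi_\Delta.
\]
Apply the stable case to the leg $(x,x')$ of $F^{-1}$ and to
$\tilde y:=\Phi_{-\Delta}(y)$. We get two legs of $\widetilde G$ from
$\tilde y$ to a point $\tilde y'=x'+O(\epsilon)$, with
$\pi^c(\tilde y'-x')=\pi^c(\tilde y-x)+o(\epsilon)$. Their images under
$\Phi_\Delta$ are legs of $G$. They are local legs, because they are spanned by
arcs of leaves that stay within $O(\sigma)$ of $p$. They lead from $y$ to
$y':=\Phi_\Delta(\tilde y')$. By \eqref{eq:Phi},
\[
\tilde y=y-V_\Delta(x)+o(\epsilon),\qquad
y'=\tilde y'+V_\Delta(x')+o(\epsilon),
\]
and the formula follows.
\end{proof}

\section{A criterion for stable accessibility}\label{sec:crit}

\begin{defi}[Robust pair]
Let $g$ be partially hyperbolic and $x\in X$. The pair $(g,x)$ is
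\emph{robust} if there is a neighbourhood $B$ of $x$ that lies in a single
accessibility class of $g'$, for every $g'$ in some $C^1$-neighbourhood of $g$.
\end{defi}

\begin{lemma}\label{lem:robust}
\begin{enumerate}
\item Robust pairs form an open subset of $\Diff^1(X)\times X$.
\item If $(g,x)$ is robust and $x'\in\cW^u_g(x)$, then $(g,x')$ is robust.
\item If $(g,x)$ is robust for all $x\in X$, then $g$ is $C^1$-stably
accessible.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is clear. For (2), the leaf $\cW^u_{g'}(y)$ meets $B$ whenever
$(g',y)$ is close to $(g,x')$. For (3), cover $X$ by the interiors of finitely
many of the sets $B$. Every $g'$ close to $g$ then has only open classes, and
$X$ is connected.
\end{proof}

\begin{lemma}\label{lem:crit}
Consider a family of $su$-paths of a map $G$, indexed by $t\in[0,1]^d$, all
starting at $y$. Suppose that they consist of local legs of a fixed sequence of
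types, with increments continuous in $t$, and let $\Psi(t)$ be the endpoint. If
$\Psi-q$ satisfies the hypothesis of Theorem \ref{thm:PM} for some $q\in\R^d$,
then $(G,y)$ is robust.
\end{lemma}

\begin{proof}
For $(g,y')$ close to $(G,y)$, the same types and increments define $su$-paths
of $g$ starting at $y'$. Their endpoint map is uniformly close to $\Psi$, so it
satisfies the same strict inequalities and takes the value $q$. Thus every $y'$
near $y$ belongs to the accessibility class of $q$ for $g$.
\end{proof}

\section{Families of paths with an almost constant endpoint}\label{sec:paths}

The following lemma is classical; compare \cite[Lemma 2.1]{BB}.

\begin{lemma}\label{lem:fiber}
Let $\psi\colon[0,1]^{d+1}\to\R^d$ be continuous. There are an index $k$ and a
point $z$ in the image of $\psi$ such that, for every $\eta>0$, some curve from
the face $\{t_k=0\}$ to the face $\{t_k=1\}$ is mapped by $\psi$ into the
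$\eta$-neighbourhood of $z$.
\end{lemma}

\begin{proof}
Cover $\R^d$ by open sets of diameter less than $1/n$, with each point in at
most $d+1$ of them; the open stars of a fine triangulation will do. The
connected components of their preimages are open and path connected. They cover
the cube, again with each point in at most $d+1$ of them. Apply Theorem
\ref{thm:leb} to a finite subcover. We get a curve from a face $\{t_{k_n}=0\}$
to the opposite face, whose image has diameter less than $1/n$. Pass to a
subsequence along which $k_n$ is constant and these images converge to a point.
\end{proof}

A \emph{selection} $\bk=(k_1,\dots,k_{Nc})$ is a choice of one index $k_l$ in
each block $\cI_l$. Let $L_\bk\subset\R^M$ be the space of vectors $\Delta$
that vanish outside the selected indices, and whose $c$ selected coordinates in
any one group are equal. It has dimension $N$.

\begin{prop}\label{prop:key}
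Let $\sigma$ be sufficiently small. For every $F\in\Diff^2(X)$ with
$d_{C^2}(F,f)<\sigma$ and every $x$ with $|x|<\sigma^2$, there is a selection
$\bk=\bk(F,x)$ with the following property. The pair $(\Phi_\Delta\circ F',y)$
is robust whenever $F'\in\Diff^2(X)$ and
\[
\Delta\in L_\bk,\qquad 0<|\Delta|\le\sigma^2,\qquad
d_{C^1}(F,F')\le|\Delta|,\qquad |y-x|\le|\Delta|.
\]
\end{prop}

\begin{proof}
\emph{Staircases.} For $1\le k\le M$ and $t_k\in[0,1]$, let \emph{step $k$}
consist of a stable leg of $F$ with increment $\sigma e_s$, followed by an
unstable leg of $F$ with increment $\sigma t_ke_u$. Starting from $x$, perform
steps $1,2,\dots,M$ in order. Let $(z,z')$ be the unstable leg of step $k$. By
\eqref{eq:leg}, both $z/\sigma$ and $z'/\sigma$ are within $o(1)$ of
$\Lambda_k$. Also $\xi(z')-\xi(z)=\sigma t_k$. So Construction \ref{con} gives
\begin{equation}\label{eq:shear}
V_\Delta(z')-V_\Delta(z)=\Delta_kt_k\,e_{j(k)}\qquad
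\text{for all }\Delta\in\R^M.
\end{equation}

\emph{The selection.} Set $z_0:=x$. Given $z_{l-1}$, let
$\psi_l\colon[0,1]^{\cI_l}\to\R^d$ be the endpoint of the $d+1$ steps of the
block $\cI_l$, started at $z_{l-1}$. Let $k_l\in\cI_l$ and $z_l$ be given by
Lemma \ref{lem:fiber} for $\psi_l$. Since each $z_l$ is in the image of
$\psi_l$, all these steps belong to staircases issued from $x$, and
\eqref{eq:shear} applies to them. This defines $\bk$, using only $F$ and $x$.

\emph{Following the staircases.} Let $\Delta,F',y$ be as in the statement, and
put $\epsilon:=|\Delta|$ and $G:=\Phi_\Delta\circ F'$. For each $l$, choose a
curve $t^l\colon[0,1]\to[0,1]^{\cI_l}$ whose $k_l$-th coordinate $\alpha_l$
satisfies $\alpha_l(0)=0$ and $\alpha_l(1)=1$, and such that
\[
|\psi_l(t^l(\tau))-z_l|\le\sigma\epsilon\qquad\text{for all }\tau\in[0,1].
\]
Take $\tau_1,\dots,\tau_{Nc}\in[0,1]$ and set $y_0:=y$. Given
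$y_{l-1}=z_{l-1}+O(\epsilon)$, apply Proposition \ref{prop:follow} successively
to the $2(d+1)$ legs of the path of $F$ from $z_{l-1}$ with parameters
$t^l(\tau_l)$. This gives a path of $G$ from $y_{l-1}$ to a point
$y_l=z_l+O(\epsilon)$. The only coordinate of $\Delta$ in $\cI_l$ that can be
nonzero is $\Delta_{k_l}$, so by \eqref{eq:shear},
\begin{equation}\label{eq:block}
\pi^c(y_l-z_l)=\pi^c(y_{l-1}-z_{l-1})
+\Delta_{k_l}\alpha_l(\tau_l)\,e_{j(k_l)}+o(\epsilon).
\end{equation}
Proposition \ref{prop:follow} is used $2M$ times in all. This number does not
depend on $\sigma$, so the estimates remain uniform. The resulting path of $G$
depends continuously on $(\tau_1,\dots,\tau_{Nc})$.

\emph{Filling a cube.} Choose a group in which the common selected coordinate
$\lambda$ of $\Delta$ has $|\lambda|=\epsilon$. Set $\tau_l=0$ for the blocks
outside this group, and renumber the remaining $\tau_l$ and $\alpha_l$ by
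$j=1,\dots,c$. Write $Y(\tau)$ for $y_{Nc}$, where $\tau\in[0,1]^c$, and put
$Z:=z_{Nc}+y-x$. Summing \eqref{eq:block}, we find
\[
Y(\tau)=Z+O(\epsilon),\qquad
\pi^c(Y(\tau)-Z)=\lambda\sum_{j=1}^c\alpha_j(\tau_j)e_j+o(\epsilon).
\]
Let $a$ range over the unit cube $[0,1]^{d-c}$ of $\E^s\oplus\E^u$. Extend the
path by a stable and an unstable leg of $G$, with increments
$\pi^s(Z-Y(\tau)+\lambda a)$ and $\pi^u(Z-Y(\tau)+\lambda a)$. These are
$O(\epsilon)$, so by \eqref{eq:leg} the new endpoint is
\[
\Psi(\tau,a)=Z+\lambda\Big(a+\sum_{j=1}^c\alpha_j(\tau_j)e_j\Big)+o(\epsilon).
\]
For small $\sigma$ the error is less than $\epsilon/2$. Lemma \ref{lem:crit}
then applies with $q:=Z+\frac\lambda2(1,\dots,1)$.
\end{proof}

\section{The proof of Theorem \ref{thmB}}

We first show that one perturbation serves for all nearby points and
parameters.

\begin{lemma}\label{lem:count}
Let $f$ and $p$ be as in the standing hypotheses, and take $N:=J+d+1$. Fix
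$\sigma$ as in Proposition \ref{prop:key}, and let $P:=\{|x|<\sigma^2\}$. Let
$\{g_\omega\}$ be a $C^2$-$J$-family, and let $\Omega\subset[0,1]^J$ be a
compact set on which $d_{C^2}(g_\omega,f)<\sigma$. Then there are arbitrarily
small $b\in\R^M$ such that $(\Phi_b\circ g_\omega,x)$ is robust for all
$(\omega,x)\in\Omega\times P$.
\end{lemma}

\begin{proof}
Let $\rho\in(0,\sigma^2]$ be any number so small that
$d_{C^2}(\Phi_b\circ g_\omega,f)<\sigma$ for all $b\in[0,\rho]^M$ and
$\omega\in\Omega$. There is $C\ge1$ such that, for these $b$,
\[
d_{C^1}(\Phi_b\circ g_\omega,\Phi_b\circ g_{\omega'})\le C|\omega-\omega'|.
\]
Suppose that for every $b\in[0,\rho]^M$ there is
$(\omega_b,x_b)\in\Omega\times P$ such that $(\Phi_b\circ g_{\omega_b},x_b)$ is
not robust.

Let $n$ be a large integer and $h:=\rho/n$. Divide $\Omega\times P$ into at
most $C'n^{J+d}$ cells of diameter at most $h/C$, with $C'$ independent of $n$.
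Label each point $b$ of the grid $\{0,h,\dots,nh\}^M$ by three items:
\begin{itemize}
\item the selection $\bk=\bk(\Phi_b\circ g_{\omega_b},x_b)$;
\item the coset $b+L_\bk$;
\item the cell that contains $(\omega_b,x_b)$.
\end{itemize}
For a given $\bk$, at most $(2n+1)^{M-N}$ cosets occur. Indeed, each has a
representative in $\{-nh,\dots,nh\}^M$ whose first selected coordinate in every
group is zero. So the number of labels is at most
\[
(d+1)^{Nc}\,(2n+1)^{M-N}\,C'n^{J+d}.
\]
This is a polynomial of degree $M-1$ in $n$, while the grid has $(n+1)^M$
points. For large $n$, two grid points $b\ne b'$ thus have the same label.

Put $\Delta:=b'-b$, $F:=\Phi_b\circ g_{\omega_b}$ and
$F':=\Phi_b\circ g_{\omega_{b'}}$. Then $\Delta\in L_{\bk(F,x_b)}$ and
$h\le|\Delta|\le\sigma^2$, while $d_{C^1}(F,F')\le h$ and $|x_{b'}-x_b|\le h$.
By Proposition \ref{prop:key}, the pair
$(\Phi_\Delta\circ F',x_{b'})=(\Phi_{b'}\circ g_{\omega_{b'}},x_{b'})$ is
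robust. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Openness holds because $C^1$-stable accessibility is an open property and
$[0,1]^J$ is compact. To prove density, fix a family $\mathbf f=\{f_\omega\}$
in $\cB$.

Given $(\omega_0,x_0)\in[0,1]^J\times X$, set $f:=f_{\omega_0}$ and choose a
non-periodic point $p\in\cW^u_f(x_0)$. Let $\sigma$, $P$ and $\Phi_b$ be as in
Lemma \ref{lem:count}. By continuity of unstable leaves, there are an open
neighbourhood $\cV$ of $\mathbf f$ in the space of families in $\cB$, and a
compact neighbourhood $\Omega\times B$ of $(\omega_0,x_0)$ in
$[0,1]^J\times X$, such that
\[
d_{C^2}(g_\omega,f)<\sigma\quad\text{and}\quad
\cW^u_{g_\omega}(x)\cap P\ne\emptyset
\qquad\text{for all }\{g_\omega\}\in\cV,\ (\omega,x)\in\Omega\times B.
\]
Let $\cO$ be the set of families in $\cV$ for which $(g_\omega,x)$ is robust
for all $(\omega,x)\in\Omega\times B$. It is open, by Lemma
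\ref{lem:robust}(1) and compactness. It is also dense in $\cV$. Indeed, for
$\{g_\omega\}\in\cV$, the family $\{\Phi_b\circ g_\omega\}$ tends to
$\{g_\omega\}$ as $b\to0$, and it preserves volume if $\{g_\omega\}$ does. By
Lemmas \ref{lem:count} and \ref{lem:robust}(2), it belongs to $\cO$ for some
arbitrarily small $b$.

Cover $[0,1]^J\times X$ by finitely many of the sets $\Omega_i\times B_i$
obtained in this way. The intersection of the corresponding sets $\cO_i$ is
dense in $\bigcap_i\cV_i$, which is a neighbourhood of $\mathbf f$. For a
family in this intersection, every pair $(g_\omega,x)$ is robust. By Lemma
\ref{lem:robust}(3), every $g_\omega$ is $C^1$-stably accessible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson,
\emph{$C^1$ density of stable ergodicity}, Adv. Math. \textbf{379} (2021),
107496.

\bibitem{AV} A. Avila, M. Viana,
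\emph{Stable accessibility with 2-dimensional center}, Ast\'erisque
\textbf{416} (2020).

\bibitem{BB} A. Balitskiy, A. Berdnikov,
\emph{Local-to-global Urysohn width estimates}, arXiv:2008.07718.

\bibitem{BK} M. Bonk, B. Kleiner,
\emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom.
\textbf{61} (2002), 81--106.

\bibitem{BHHTU} K. Burns, F. Rodriguez Hertz, M. A. Rodriguez Hertz,
A. Talitskaya, R. Ures,
\emph{Density of accessibility for partially hyperbolic diffeomorphisms with
one-dimensional center}, Discrete Contin. Dyn. Syst. \textbf{22} (2008),
75--88.

\bibitem{BW2} K. Burns, A. Wilkinson,
\emph{Stable ergodicity of skew products}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{32} (1999), 859--889.

\bibitem{BW} K. Burns, A. Wilkinson,
\emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math.
\textbf{171} (2010), 451--489.

\bibitem{DW} D. Dolgopyat, A. Wilkinson,
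\emph{Stable accessibility is $C^1$ dense}, Ast\'erisque \textbf{287} (2003),
33--60.

\bibitem{GPS} M. Grayson, C. Pugh, M. Shub,
\emph{Stably ergodic diffeomorphisms}, Ann. of Math. \textbf{140} (1994),
295--329.

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub,
\emph{Invariant manifolds}, Lecture Notes in Math. \textbf{583}, Springer,
1977.

\bibitem{HS} V. Horita, M. Sambarino,
\emph{Stable ergodicity and accessibility for certain partially hyperbolic
diffeomorphisms with bidimensional center leaves}, Comment. Math. Helv.
\textbf{92} (2017); arXiv:1603.00053.

\bibitem{HW} W. Hurewicz, H. Wallman,
\emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{Ku} W. Kulpa,
\emph{The Poincar\'e--Miranda theorem}, Amer. Math. Monthly \textbf{104}
(1997), 545--550.

\bibitem{LP} M. Leguil, L. P. Pi\~neyr\'ua,
\emph{Accessibility for dynamically coherent partially hyperbolic
diffeomorphisms with 2D center}, arXiv:2112.12762.

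\bibitem{LZ} M. Leguil, Z. Zhang,
\emph{$C^r$-prevalence of stable ergodicity for a class of partially
hyperbolic systems}, J. Eur. Math. Soc. \textbf{24} (2022), 3379--3438;
arXiv:1507.03556.

\bibitem{PS} C. Pugh, M. Shub,
\emph{Stably ergodic dynamical systems and partial hyperbolicity},
J. Complexity \textbf{13} (1997), 125--179.

\bibitem{PS2} C. Pugh, M. Shub,
\emph{Stable ergodicity and julienne quasi-conformality}, J. Eur. Math. Soc.
\textbf{2} (2000), 1--52.

\bibitem{PSW} C. Pugh, M. Shub, A. Wilkinson,
\emph{H\"older foliations}, Duke Math. J. \textbf{86} (1997), 517--546.

\bibitem{RHRHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures,
\emph{Accessibility and stable ergodicity for partially hyperbolic
diffeomorphisms with 1D-center bundle}, Invent. Math. \textbf{172} (2008),
353--381.

\bibitem{Z} Z. Zhang,
\emph{On stable transitivity of finitely generated groups of volume preserving
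diffeomorphisms}, arXiv:1701.05272.

\end{thebibliography}

\end{document}
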